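\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\CC}{\mathsf C}
\newcommand{\DD}{\mathsf D}
\newcommand{\HH}{\mathsf H}
\newcommand{\JJ}{\mathsf J}
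\newcommand{\TT}{\mathsf T}
\newcommand{\Tr}{\mathsf P}
\newcommand{\Reg}{\mathsf R}
\newcommand{\bd}{\mathsf D^{\mathrm b}}
\newcommand{\sing}{\mathsf D_{\mathsf{Sg}}^{\mathsf{gr}}}
\newcommand{\xsing}{\mathsf D_{\mathsf{Sg}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\soc}{soc}

\begin{document}

\title[Hereditary tilting objects in singularity categories]{Hereditary tilting objects in singularity categories and del Pezzo manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complex Gorenstein isolated singularities whose graded singularity category admits a tilting object with hereditary endomorphism algebra. They are exactly the rings of hereditary representation type, that is, those whose ungraded singularity category is an orbit category of the derived category of a quiver. Apart from the simple singularities and one family in each of the dimensions $0$ and $1$, there are fifteen of them: the cones over the del Pezzo manifolds of degree at least $5$. It follows that exactly seven acyclic cluster categories are singularity categories of such rings. Our method combines a bound on the annihilator of the singularity category, obtained from a general curve section, with Koszul duality for the tangent cone.
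\end{abstract}

\thanks{2020 \emph{Mathematics Subject Classification.} 13C14, 16G50, 16G20, 18G80, 14J45}
\thanks{\emph{Key words and phrases.} Singularity category, tilting theory, hereditary representation type, cluster category, Koszul algebra, del Pezzo manifold}
\maketitle
\tableofcontents

\section{Introduction}

The singularity category $\xsing(R)$ of a Gorenstein ring $R$ is the quotient of its bounded derived category by the perfect complexes. It is equivalent to the stable category of Cohen--Macaulay modules \cite{Buc87}. For a graded ring $S$, a tilting object in the graded version $\sing(S)$ turns the study of these modules into a problem about a finite-dimensional algebra. Many such objects are known \cite{Iya18}. For quotient singularities and their noncommutative analogues they were constructed in \cite{AIR15, IT13, MU16}, and Thibault \cite{Thi20} extended these constructions by means of Orlov's semiorthogonal decomposition.

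What one learns from a tilting object depends on its endomorphism algebra. The best case is the path algebra $kQ$ of an acyclic quiver. Then every Cohen--Macaulay module over the completion $R$ of $S$ comes from representations of $Q$, and
\[
 \xsing(R)\cong \bd(kQ)/F
\]
for an autoequivalence $F$. Hanihara \cite{Han23} says that a complete Gorenstein local ring is of \emph{hereditary representation type} if it admits such an equivalence. No grading is assumed in this definition.

\begin{question*}
Which Gorenstein singularities admit a tilting object with hereditary endomorphism algebra? Which are of hereditary representation type?
\end{question*}

The simple singularities are examples \cite{KST07, BIY20}. Iyama--Yoshino \cite{IY08} classified the rigid Cohen--Macaulay modules over the quotient singularities $\frac13(1,1,1)$ and $\frac12(1,1,1,1)$. Their results were explained by Keller--Reiten \cite{KR08} and Keller--Murfet--Van den Bergh \cite{KMV11}, who found equivalences as above with Kronecker quivers. G\'elinas \cite{Gel18} showed that cones over del Pezzo surfaces of degree at least $4$ lead to quivers or to weighted projective lines. Hanihara \cite{Han23} found a family of curve singularities and three Segre products. We answer the question completely over $k=\mathbb C$.

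\begin{thma}
Let $R$ be a commutative complete Gorenstein local $k$-algebra with residue field $k$. Assume that $R$ is not regular and has an isolated singularity. The following are equivalent.
\begin{enumerate}
\item $R$ is of hereditary representation type.
\item $R$ is the completion of a positively graded algebra $S$ such that $\sing(S)$ has a tilting object with hereditary endomorphism algebra.
\item $R$ is one of the following:
\begin{enumerate}[a)]
\item a simple hypersurface singularity;
\item an artinian algebra with Hilbert function $(1,n,1)$, where $n\geq2$;
\item an elliptic $m$-fold point, that is, the union of $m$ general lines through the origin of $\mathbb A^{m-1}$, where $m\geq4$;
\item the completed cone over one of the fifteen del Pezzo manifolds of degree at least $5$.
\end{enumerate}
\end{enumerate}
In the cases b), c) and d), the algebra $S$ in (2) is necessarily generated in a single degree.
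\end{thma}

In particular, every example of dimension $2$, or of dimension at least $8$, is a simple singularity. The quivers in case d) are listed in Theorem \ref{thm:tilting}. The two quotient singularities and the three Segre products above are the cones over $\PP^2$, $\PP^3$, $\PP^1\times\PP^1$, the blow-up of $\PP^3$ at a point, and $\PP^2\times\PP^2$. The main new assertion is that the list is complete. Some of its members, such as the cone over $\Gr(2,5)$, also appear to be new examples.

The theorem shows how far the example of Keller--Reiten extends.

\begin{thmb}
Let $R$ be as in Theorem A. Then $\xsing(R)$ is triangle equivalent to the cluster category of an acyclic quiver if and only if $R$ is an ordinary double point of odd dimension or the completed cone over one of the six del Pezzo surfaces of degree at least $5$.
\end{thmb}

To prove that (1) implies (3), we have to recover a projective variety from an abstract equivalence of categories. We first show that the square of the maximal ideal annihilates $\xsing(R)$. Testing this on the normalisation of a general curve section bounds the multiplicity of $R$. If $R$ is not a hypersurface, the bound forces its tangent cone to be Koszul. We then use the hereditary property again, on the Koszul dual side, to show that the tangent cone has an isolated singularity. At this point Fujita's classification applies. For the converse we compare Orlov's decomposition with an exceptional collection, as in \cite{KMV11, Thi20}. We do not treat noncommutative rings, nor the existence of tilting objects of higher global dimension.

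\subsection*{Notation}
Throughout, $k=\mathbb C$, all categories and functors are $k$-linear, and $D=\Hom_k(-,k)$. A positively graded algebra $S$ is commutative and finitely generated, with $S_0=k$. Quivers are finite and acyclic, but need not be connected. The Auslander--Reiten translation is denoted by $\tau$.

\section{Preliminaries}

\subsection{Singularity categories}

\begin{setting}\label{setting}
Let $(R,\m)$ be as in Theorem A. Let $d=\dim R$ and $n=\dim_k\m/\m^2-d$. We put
\[
 \CC:=\xsing(R),\qquad U:=\Ext^*_R(k,k),\qquad \widehat U:=\bigoplus_{i\in\Z}\Hom_\CC(k,k[i]).
\]
\end{setting}

We shall use the following facts.
\begin{enumerate}[(S1)]
\item The category $\CC$ is Hom-finite and Krull--Schmidt, with Serre functor $[d-1]$ \cite{Aus78}. For finitely generated modules, $\Ext^i_R(M,N)\cong\Hom_\CC(M,N[i])$ if $i>d$ \cite{Buc87}.
\item If $M\in\CC$ satisfies $\Hom_\CC(k,M[i])=0$ for $i\gg0$, then $M=0$. Indeed, a Cohen--Macaulay module of finite injective dimension is free.
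\item The algebra $U$ is the enveloping algebra of a graded Lie algebra $\mathfrak g$ with $\mathfrak g^1=U^1$ and $\mathfrak g^2\neq0$ \cite[Section 10]{Avr98}. By the Poincar\'e--Birkhoff--Witt theorem, $U^2$ contains a nonzerodivisor, so $U\to\widehat U$ is injective. For the same reason, if $0\neq\xi\in U^1$ and $\xi^2=0$, then $U$ is free over $k[\xi]/(\xi^2)$.
\item If $R$ is a hypersurface, that is, $n=1$, then $[2]\cong\mathrm{id}$. In this case $\CC$ has finitely many indecomposable objects if and only if $R$ is simple \cite{BGS87, Kno87}.
\item If a nonzero direct summand of $k$ in $\CC$ is periodic under $[1]$, then $R$ is a hypersurface. Indeed, a nonzero summand of a syzygy of $k$ has the same complexity as $k$ \cite[Corollary 9]{Avr96}, and $k$ has bounded Betti numbers only over hypersurfaces.
\end{enumerate}

\begin{definition}
A \emph{precovering} of $\CC$ consists of a category $\DD=\bd(kQ)$, a triangle autoequivalence $F$ of $\DD$, a triangle functor $\pi:\DD\to\CC$ and an isomorphism $\pi F\cong\pi$ which induce bijections
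\begin{equation}\label{eq:cover}
 \bigoplus_{p\in\Z}\Hom_\DD(Y,F^pZ)\xrightarrow{\sim}\Hom_\CC(\pi Y,\pi Z).
\end{equation}
We also require $k$ to lie in the essential image of $\pi$.
\end{definition}

Thus $R$ is of hereditary representation type if and only if there is a dense precovering. If $R$ is the completion of a positively graded algebra $S$, then the completion functor $\sing(S)\to\CC$ satisfies \eqref{eq:cover} with $F=(1)$ \cite[Proposition 1.4]{KMV11}. So condition (2) of Theorem A provides a precovering.

\begin{remark}
Hereditary representation type already implies that the singularity is isolated. The spaces in \eqref{eq:cover} have countable dimension, and a finitely generated $R$-module of countable dimension has finite length.
\end{remark}

\subsection{Hereditary hearts and quivers}

The heart $\HH$ of a bounded t-structure is \emph{hereditary} if $\Hom(\HH,\HH[i])=0$ for $i\geq2$. Every indecomposable object then lies in a shift of $\HH$.

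Let $Q$ be connected and not Dynkin. We refer to \cite{Hap88, Ker96} for the structure of $\bd(kQ)$. Let $\Tr$ be the set of objects $\tau^mP$, where $m\in\Z$ and $P$ is indecomposable projective. Let $\Reg$ be the set of indecomposable regular modules. Every indecomposable object is a shift of a unique object of $\Tr\cup\Reg$.
\begin{enumerate}[(Q1)]
\item The objects of $\Tr$ have endomorphism ring $k$. For $Y\in\Tr$ and $m>0$, there is no chain of nonzero morphisms in $\Tr$ from $Y$ to $\tau^mY$.
\item If $Q$ is tame, the objects of $\Reg$ are $\tau$-periodic. If $Q$ is wild and $Y,Z\in\Reg$, then $\Hom(\tau^mY,Z)=0$ for $m\gg0$, and $\dim_k\tau^mY$ grows exponentially in $m$.
\end{enumerate}
The categories
\[
 \HH^-:=\add(\Tr\cup\Reg),\qquad \HH^+:=\add(\Reg\cup\Tr[1])
\]
are tilts of the module category at split torsion pairs. They are stable under $\tau$, so they are hereditary hearts by Serre duality.

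Let $F$ be a triangle autoequivalence. The shifts of $\Tr$ are the Auslander--Reiten components with finitely many $\tau$-orbits and no periodic objects. Hence $F\Tr=\Tr[s]$ for an integer $s$, which we call the \emph{degree} of $F$. Among the shifts of regular modules, those in $\Reg$ are the ones receiving a nonzero map from $\Tr$. Therefore $F\Reg=\Reg[s]$ and $F\HH^\pm=\HH^\pm[s]$.

\subsection{Koszul algebras and del Pezzo manifolds}

Let $G$ be a Gorenstein algebra generated in degree $1$, with Hilbert series
\begin{equation}\label{eq:hilb}
 \frac{1+nt+t^2}{(1-t)^d},\qquad n\geq2.
\end{equation}
Its quotient $\bar G$ by a linear system of parameters is the quadratic dual of $k\langle y_1,\dots,y_n\rangle/(\sum y_i^2)$. So $\bar G$ is Koszul, and hence so is $G$ \cite{PP05}. The space $\Ext^*_G(k,G)$ is one-dimensional, of cohomological degree $d$ and internal degree $2-d$.

A \emph{del Pezzo manifold} is a smooth projective variety $V$ of dimension $d-1\geq2$ with an ample line bundle $\OO(1)$ such that $\omega_V\cong\OO(2-d)$. Its \emph{cone} is the algebra $\bigoplus_{j\geq0}H^0(\OO(j))$.

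\begin{theorem}[{\cite[Section 8]{Fuj90}}]\label{thm:fujita}
Up to isomorphism, there are fifteen del Pezzo manifolds of degree at least $5$:
\begin{itemize}
\item $\PP^1\times\PP^1$ and the blow-ups of $\PP^2$ at $0\leq r\leq4$ general points;
\item $\PP^3$, its blow-up at a point, $(\PP^1)^3$, the flag threefold and $\PP^2\times\PP^2$;
\item the smooth linear sections of $\Gr(2,5)\subset\PP^9$ of dimensions $3,4,5,6$.
\end{itemize}
Their cones are Gorenstein and generated in degree $1$, with Hilbert series \eqref{eq:hilb}, where $n+2$ is the degree.
\end{theorem}

\section{A bound on the multiplicity}

In this section and the next, we fix a precovering $\pi:\DD\to\CC$. Our first aim is the following result.

\begin{theorem}\label{thm:mult}
The functor $\pi$ is dense. Either $R$ is a simple singularity, or $n\geq2$ and the tangent cone $G:=\gr_\m R$ is Gorenstein with Hilbert series \eqref{eq:hilb}.
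\end{theorem}

\subsection{Precoverings}

The functor $F$ permutes the connected components of $\DD$. Keep one component from each orbit, and replace $F$ on it by the least positive power which preserves it. This gives a precovering with the same essential image. We thus assume that $F$ preserves each component.

Since $\CC$ is Hom-finite, $F$ acts freely on the isomorphism classes of indecomposable objects. If $Y$ is indecomposable, then $\End(\pi Y)$ is a finite-dimensional graded algebra whose degree $0$ part is local. So $\pi Y$ is indecomposable. By \eqref{eq:cover}, two indecomposable objects have isomorphic images if and only if they lie in the same $F$-orbit.

\begin{lemma}\label{lem:dense}
The degree of $F$ is nonzero on each non-Dynkin component. The functor $\pi$ is dense and preserves Auslander--Reiten triangles. In particular, $\pi\tau Y\cong\pi Y[d-2]$.
\end{lemma}

\begin{proof}
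If the degree were $0$ on a component, every object $Y$ of that component would satisfy $\Hom_\CC(k,\pi Y[i])=0$ for $i\gg0$. This contradicts (S2), since $\pi$ is faithful. A Dynkin component has finitely many $\tau$-orbits, and hence finitely many $F$-orbits. We can therefore choose representatives of all $F$-orbits of indecomposable objects within a bounded range of cohomological degrees.

Density is a variant of Keller's theorem \cite{Kel05}, and we prove it directly. Let $M\in\CC$. The cohomological functor $h=\Hom_\CC(\pi-,M)$ has finite-dimensional values. By \cite[Lemma 2.14]{CKN01}, it is represented by an object $\widetilde M$ of the unbounded derived category of $kQ$. This object is a direct sum of shifted indecomposable modules, with finitely many in each degree. The multiplicity of $Z$ in $\widetilde M$ is the dimension of $(h/\operatorname{rad}h)(Z)$, so it is constant along $F$-orbits.

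Let $Y\in\DD$ be the sum of those summands of $\widetilde M$ which are isomorphic to a chosen representative. Its inclusion in $\widetilde M$ corresponds to a map $u:\pi Y\to M$. Consider
\[
 u_*:\ \bigoplus_p\Hom_\DD(-,F^pY)=\Hom_\CC(\pi-,\pi Y)\longrightarrow h.
\]
It is bijective modulo radicals at the representatives, and so at every indecomposable object. The corresponding map $\bigoplus_pF^pY\to\widetilde M$ is thus an isomorphism on each cohomology module, and $u_*$ is an isomorphism. The cone of $u$ receives no nonzero map from a shift of $k$, so it vanishes by (S2).

Finally, let $Y$ and $Z$ be indecomposable. A non-isomorphism $\pi Z\to\pi Y$ is a sum of images of non-isomorphisms $F^pZ\to Y$. Since $\pi$ is faithful and dense, it preserves Auslander--Reiten triangles. The last assertion follows from (S1).
\end{proof}

\begin{lemma}\label{lem:hyp}
If $R$ is a hypersurface, then it is simple. Otherwise, no component of $\DD$ is Dynkin.
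\end{lemma}

\begin{proof}
Let $R$ be a hypersurface and let $Y\in\Tr$ lie in a non-Dynkin component. Then $\pi\tau^2Y\cong\pi Y[2d-4]\cong\pi Y$, so $\tau^2Y\cong F^pY$ for some $p$. As the degree of $F$ is nonzero, we get $p=0$, contradicting (Q1). So all components are Dynkin, and $\CC$ has finitely many indecomposable objects. By (S4), $R$ is simple.

Conversely, suppose that some component is Dynkin. By (S2), a preimage of $k$ has an indecomposable summand in it. The image of this summand has only finitely many non-isomorphic shifts, so $R$ is a hypersurface by (S5).
\end{proof}

Until the end of Section \ref{sec:cone} we assume that $n\geq2$. Inverting $F$ on some components, we also assume that its degree $s$ is positive on each of them. Let $\HH\subset\DD$ be the heart given on each component by $\HH^-$ if $d\leq2$, and by $\HH^+$ if $d\geq3$.

A nonzero morphism from $\HH[i]$ to $\HH[j]$ has $j-i\in\{0,1\}$, and $F$ preserves this difference. The images of the morphisms with $j-i=1$ therefore span an ideal $\JJ$ of $\CC$, with $\JJ^2=0$ and $\JJ[1]=\JJ$. For $Y,Z\in\HH$ we have
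\begin{equation}\label{eq:two}
 \Hom_\CC(\pi Y,\pi Z)=\Hom_\DD(Y,Z)\oplus\Hom_\DD(Y,FZ).
\end{equation}
The second summand is $\JJ(\pi Y,\pi Z)$, and it vanishes if $s\geq2$.

\begin{lemma}\label{lem:m2}
Each $r\in\m$ acts on each object of $\CC$ by a morphism in $\JJ$. In particular, $\m^2$ annihilates $\CC$.
\end{lemma}

\begin{proof}
It suffices to consider $\pi Y$ with $Y\in\HH$. Let $r_Y\in\End(Y)$ be the first component of $r\cdot\mathrm{id}_{\pi Y}$ in \eqref{eq:two}. It is nilpotent and natural in $Y$. By (Q1), it vanishes if $Y$ is indecomposable and not regular. A regular module is a quotient of a projective module, which lies in $\HH^-$. It is also a submodule of an injective module, which lies in $\HH^+$. So $r_Y=0$ for all $Y$.
\end{proof}

Next we locate the residue field in $\DD$.

\begin{lemma}\label{lem:ample}
Suppose that $k$ is indecomposable in $\CC$, so that $Q$ is connected by (S2), and that $s=1$. Write $k=\pi X$ with $X\in\HH$, and let $\sigma:=F^{-1}[1]$, an autoequivalence of $\HH$.
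\begin{enumerate}[a)]
\item We have $\tau Y\cong\sigma^{d-2}Y$ for all $Y$, and $d\neq2$.
\item If $d\leq1$, then $X\in\Tr$. If $d\geq3$, then $X\in\Reg$ and $Q$ is wild.
\item For each $Y\in\HH$, we have $\Ext^1_\HH(X,\sigma^iY)=0$ for $i\gg0$.
\item Let $E:=\bigoplus_i\Hom(X,\sigma^iX)$, with product $fg=\sigma^j(f)\circ g$ for $g\in E^j$. There is a homomorphism of graded algebras $U\to E$ which is bijective in large degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\pi\sigma\cong[1]\pi$. For indecomposable $Y\in\HH$, the objects $\tau Y$ and $\sigma^{d-2}Y$ thus have isomorphic images. Both lie in $\HH$, so they are isomorphic. Then $d\neq2$ by (Q1).

By \eqref{eq:two}, the algebra $E$ is the quotient of $\widehat U$ by an ideal of square zero, whose part of degree $i$ is $\Ext^1_\HH(X,\sigma^{i-1}X)$. The powers of a nonzerodivisor in $U^2$ do not lie in this ideal. Hence $E^{2m}\neq0$ for all $m\geq0$. By a), this gives $\Hom(\tau^{2m}X,X)\neq0$ for all $m\geq0$ if $d\leq1$, and $\Hom(X,\tau^{2m}X)\neq0$ if $d\geq3$. Moreover, $X$ is not $\tau$-periodic, by (S5). Now b) follows from (Q1) and (Q2).

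For c), it suffices by a) to show that $\Ext^1_\HH(X,\tau^{-m}Y)=0$ if $d\leq1$, and that $\Ext^1_\HH(X,\tau^mY)=0$ if $d\geq3$, for each indecomposable $Y\in\HH$ and $m\gg0$. In the first case, $X$ is a $\tau$-translate of a projective module and $\tau^{-m}Y$ is a module for $m\gg0$. In the second case, the group is dual to $\Hom(\tau^{m-1}Y,X)$. This always vanishes if $Y\in\Tr[1]$, and it vanishes for $m\gg0$ by (Q2) if $Y\in\Reg$.

Finally, d) follows from c) and (S1).
\end{proof}

\subsection{General curve sections}

The next statement does not involve the precovering.

\begin{proposition}\label{prop:ann}
Let $d\geq1$. There are elements $x_1,\dots,x_d$, linearly independent modulo $\m^2$ and generating a reduction of $\m$, such that:
\begin{enumerate}[a)]
\item the curve $C:=R/(x_1,\dots,x_{d-1})$ is reduced;
\item if $r\in R$ annihilates $\CC$, then its image lies in the conductor $\mathfrak c$ of $C$, and $\m r\subset(x_1,\dots,x_d)$.
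\end{enumerate}
\end{proposition}

\begin{remark}
For $d=1$, the containment in the conductor is due to Esentepe \cite{Ese20}. The first part of the proof is a form of Teissier's idealistic Bertini theorem. The splitting in the second part is modelled on the weak liftings of \cite{ADS93}.
\end{remark}

\begin{proof}
Write $R=k[[z_1,\dots,z_e]]/(f_1,\dots,f_c)$ with $e=d+n$. Choose a countable subfield $k_0\subset k$ over which the $f_a$ and the tangent cone are defined. Let $u_{il}\in k$ be algebraically independent over $k_0$, and put $x_i=\sum_lu_{il}z_l$. The initial forms of the $x_i$ are a system of parameters of the tangent cone, so the $x_i$ generate a reduction of $\m$.

Let $\gamma:R\to k[[t]]$ be the normalisation of a branch of $C$, and put $\gamma_l=\gamma(z_l)$. Choose $j$ such that $\gamma_j$ has least order. For $i<d$, extend $\partial/\partial u_{ij}$ to a $k_0$-derivation $\partial_i$ of $k$, and let it act on power series coefficientwise. Applying $\partial_i$ to the equations $\gamma(f_a)=0$ and $\gamma(x_{i'})=0$, where $i'<d$, gives
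\[
 \sum_l\gamma\Big(\frac{\partial f_a}{\partial z_l}\Big)\,\partial_i\gamma_l=0,
 \qquad
 \sum_lu_{i'l}\,\partial_i\gamma_l=-\delta_{ii'}\gamma_j .
\]
Each $\partial_i\gamma_l$ is divisible by $\gamma_j$. Hence $z_l\mapsto-\partial_i\gamma_l/\gamma_j$ defines a $k$-derivation $\theta_i:R\to k[[t]]$ with $\theta_i(x_{i'})=\delta_{ii'}$.

In particular, $x_1,\dots,x_{d-1}$ form a regular system of parameters of the regular local ring $R_{\ker\gamma}$. As $C$ is Cohen--Macaulay, it is reduced. Let $L$ be its normalisation. Taking all branches together, we obtain derivations $\theta_i:R\to L$ with $\theta_i(x_{i'})=\delta_{ii'}$.

We claim that $L$ is a direct summand of $L\otimes^{\mathbf L}_RC$ in the derived category of $C$. Let $a\in R$ act on $L[\varepsilon]/(\varepsilon^2)$ as $a+\theta_i(a)\varepsilon$. This is a self-extension of $L$, with class $\eta_i\in\Ext^1_R(L,L)$, on which $x_{i'}$ acts as $\delta_{ii'}\varepsilon$. The Koszul complex identifies $\Ext^*_R(C,L)$ with $L\otimes_k\bigwedge^*k^{d-1}$. Under this identification, $\eta_i$ acts up to sign as exterior multiplication by the $i$th basis vector. Thus $\eta:=\eta_1\cdots\eta_{d-1}$ induces an isomorphism
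\begin{equation}\label{eq:eta}
 L=\Hom_R(C,L)\xrightarrow{\sim}\Ext_R^{d-1}(C,L).
\end{equation}
By adjunction, $\eta$ corresponds to a morphism
\[
 L\longrightarrow\mathbf R\!\Hom_R(C,L)[d-1]\cong L\otimes^{\mathbf L}_RC
\]
in the derived category of $C$. The target has no cohomology in positive degrees, so it maps to its own $H^0$. The composite is \eqref{eq:eta}, which proves the claim.

The functor $-\otimes_R^{\mathbf L}C$ induces an $R$-linear functor $\CC\to\xsing(C)$. So if $r$ annihilates $\CC$, then it annihilates the Cohen--Macaulay module $L$ in $\xsing(C)$. This means that multiplication by $r$ on $L$ factors through a free $C$-module. Every homomorphism $L\to C$ has image in $\mathfrak c$, and therefore $r\in\mathfrak cL=\mathfrak c$. Finally, $\m L=x_dL$, because $x_dC$ is a reduction of $\m C$. Hence $\m\mathfrak c=x_d\mathfrak c\subset x_dC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
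By Lemmas \ref{lem:dense} and \ref{lem:hyp}, it remains to determine $G$ when $n\geq2$. Put $\bar R=R/(x_1,\dots,x_d)$. We show that $\m^3\bar R=0$. For $d\geq1$, this follows from Lemma \ref{lem:m2} and Proposition \ref{prop:ann}.

Let $d=0$, so that $k$ is indecomposable in $\CC$. The module $N=\m/\soc R$ is the middle term of the Auslander--Reiten triangle starting at $\m=k[-1]$. We claim that $\m$ annihilates $N$ in $\CC$. If $s\geq2$, this follows from Lemma \ref{lem:m2} and \eqref{eq:two}. If $s=1$, then $N$ is a sum of objects $\pi Y$ with $Y\in\Tr$, by Lemmas \ref{lem:dense} and \ref{lem:ample}. Since $\tau Y\cong\sigma^{-2}Y$,
\[
 \JJ(\pi Y,\pi Y)=\Ext^1_\HH(Y,\sigma^{-1}Y)\cong D\Hom(\sigma^{-1}Y,\sigma^{-2}Y).
\]
A nonzero element would give a chain $Y\to\sigma^{-1}Y\to\tau Y$, contrary to (Q1). This proves the claim. The annihilator of $N$ is $(0:\m^2)$, so every map $N\to R$ has image in $(0:(0:\m^2))=\m^2$. The claim now yields $\m N\subset\m^2N$. Thus $\m N=0$ and $\m^3=0$.

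In all cases, the Gorenstein ring $\bar R$ has Hilbert function $(1,n,1)$, and $R$ has multiplicity $n+2$. Sally \cite{Sal80} proved that a Gorenstein local ring whose multiplicity exceeds its codimension by $2$ has a Gorenstein tangent cone. Its Hilbert series is then \eqref{eq:hilb}.
\end{proof}

\section{The tangent cone}\label{sec:cone}

We keep the notation of the previous section, and in particular $n\geq2$. We now show that $G$ has an isolated singularity and that it determines $R$.

\begin{theorem}\label{thm:necessary}
The ring $R$ is one of those in b), c) or d) of Theorem A.
\end{theorem}

Since $G$ is Koszul, $k$ has the same Betti numbers over $R$ and over $G$ \cite{Fro87}. The subalgebra of $U$ generated by $U^1$ is the quadratic dual $G^!$ \cite{Lof86}. Hence $U\cong G^!$.

\begin{lemma}\label{lem:indec}
The hypotheses of Lemma \ref{lem:ample} hold.
\end{lemma}

\begin{proof}
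Equip $\bigoplus_{i,j}U^i\otimes G_j$ with the differential given by the canonical element of $U^1\otimes G_1$. Graded by $i$, this complex computes $\Ext^*_G(k,G)$. Graded by $j$, it computes $\Ext^*_U(k,U)$. Its cohomology is concentrated in $(i,j)=(d,2)$, so $\Ext^j_U(k,U)=0$ for $j=0,1$. Every degree $0$ endomorphism of the right ideal $U^{>d}$ therefore extends to $U$, and is a scalar.

An idempotent $\epsilon\in\End_\CC(k)$ acts on $U^{>d}=\widehat U^{>d}$ by left multiplication. Hence $\epsilon$ or $1-\epsilon$ acts as zero, and its image vanishes by (S2). So $k$ is indecomposable.

If $s\geq2$, then every map $k\to k[1]$ lies in $\JJ$. As $U$ is generated by $U^1$, this would give $U^2=0$. So $s=1$.
\end{proof}

\begin{proposition}\label{prop:smooth}
The algebra $G$ has an isolated singularity.
\end{proposition}

\begin{proof}
The closed points of $\operatorname{Spec}G$ other than the vertex are the nonzero elements $\xi\in DG_1=U^1$ with $\xi^2=0$. Fix such a point, with residue field $k_\xi$. By the Koszul bimodule resolution of $G$, the space $\Ext^*_G(k_\xi,k_\xi)$ is the cohomology of $U$ with the differential
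\[
 u\longmapsto\xi u-(-1)^{\deg u}u\xi .
\]
We must show that it vanishes in large degrees. On the subcomplex $\xi U$ and on the quotient $U/\xi U$, the differential is right multiplication by $\xi$, up to sign. These two right modules are isomorphic up to a degree shift, by (S3). It thus suffices to show that right multiplication by $\xi$ is exact on $\xi U$ in large degrees.

By Lemma \ref{lem:ample} d), we may regard $\xi$ as a map $X\to\sigma X$. It defines a complex
\[
 \cdots\to\sigma^{-1}X\to X\xrightarrow{\xi}\sigma X\to\cdots
\]
in $\HH$. Let $W$ be its cohomology at $X$. By Lemma \ref{lem:ample} c), for $i\gg0$ the space $\Hom(X,\sigma^iW)$ is the cohomology at $U^i$ of left multiplication by $\xi$. This is zero by (S3). Using \eqref{eq:two} and Lemma \ref{lem:ample} c) again, we get $\Hom_\CC(k,\pi W[i])=0$ for $i\gg0$. Hence $W=0$.

Put $K=\ker\xi$. We obtain an exact sequence
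\[
 0\to K\to X\to\sigma K\to0,
\]
and $\Hom(X,\sigma^iK)=\xi U^{i-1}$ for $i\gg0$. Since $\HH$ is hereditary, the group $\Ext^1_\HH(K,\sigma^iK)$ is a quotient of $\Ext^1_\HH(X,\sigma^iK)$. So it vanishes for $i\gg0$.

Now let $i\gg0$, and let $g:X\to\sigma^iK$ satisfy $g\xi=0$, that is, $\sigma(g)\circ\xi=0$. Then $g$ vanishes on $K$, so it factors through a map $\sigma K\to\sigma^iK$. As $\sigma X/\sigma K\cong\sigma^2K$ and $\Ext^1_\HH(\sigma^2K,\sigma^iK)=0$, this map extends to $g':\sigma X\to\sigma^iK$. Thus $g=(\sigma^{-1}g')\xi$ with $\sigma^{-1}g'\in\xi U$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
The case $d=0$ is Theorem \ref{thm:mult}, and $d=2$ is excluded by Lemma \ref{lem:ample}.

Let $d=1$. By Proposition \ref{prop:smooth}, $\operatorname{Proj}G$ consists of $m=n+2$ reduced points. The blow-up $L=R[\m/x_1]$ therefore satisfies $L/x_1L\cong k^m$. So $L=k[[t]]^m$ with $t=x_1$, and $L$ is the normalisation of $R$. The conductor contains $\m^2L=t^2L$, by Lemma \ref{lem:m2} and Proposition \ref{prop:ann}. Hence
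\[
 R=k\oplus tW\oplus t^2L,
\]
where $W\cong G_1$ is a hyperplane in $k^m$. Thus $\dim_kL/R=m$. As $R$ is Gorenstein, its conductor has colength $2m$ in $L$, and so equals $t^2L$. Consequently $W$ contains no coordinate vector. After rescaling $t$ on each branch, $W$ is given by $\sum w_i=0$. This is the elliptic $m$-fold point.

Let $d\geq3$. The space $\Hom_\CC(\pi(kQ),k[(d-2)m])$ contains $\Hom(kQ,\tau^mX)$. By Lemma \ref{lem:ample} and (Q2), the Betti numbers of $\pi(kQ)$ are not polynomially bounded. So $R$ is not a complete intersection \cite[Section 9]{Avr98}. Gorenstein rings of codimension $2$ are complete intersections, and therefore $n\geq3$. By Proposition \ref{prop:smooth}, $G$ is a normal domain and $V=\operatorname{Proj}G$ is smooth. By \eqref{eq:hilb}, $V$ is a del Pezzo manifold of degree $n+2\geq5$ with cone $G$.

It remains to show that $R$ is the completion of $G$. We first check that
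\begin{equation}\label{eq:van}
 H^1(T_V(j))=0\quad\text{for all }j\geq0.
\end{equation}
The manifolds of Theorem \ref{thm:fujita} satisfy $H^1(T_V)=0$. Indeed, their deformations are unobstructed, and they are distinguished by degree and diffeomorphism type, so their Kuranishi families are isotrivial. Put $v=\dim V$, so that $T_V(1-q)\cong\Omega_V^{v-1}(v-q)$. The $q$th cohomology of this bundle vanishes for $2\leq q<v$ by the Kodaira--Akizuki--Nakano theorem. It vanishes for $q=v$ because $h^{1,0}(V)=0$. So $T_V$ is $1$-regular in the sense of Castelnuovo--Mumford, which gives \eqref{eq:van}.

We finish with the usual deformation argument. Write $G=k[z]/I$, where $I$ is generated by quadrics $q_a$. Write $R=k[[z]]/(f_a)$, where $f_a$ has initial form $q_a$. Suppose that $f_a=q_a+g_a+\cdots$, with all $g_a$ of degree $2+j$ for some $j\geq1$. If $\sum b_aq_a=0$ is a homogeneous relation, then $\sum b_ag_a$ is zero or is the initial form of $\sum b_af_a$, so it lies in $I$. Hence $q_a\mapsto g_a$ defines a map $I\to G$ of degree $j$. This is a section of the $j$th twist of the normal bundle of $V$.

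By \eqref{eq:van}, the Euler sequence and $H^1(\OO(j))=0$, there are forms $h_l$ of degree $j+1$ such that
\[
 g_a\equiv\sum_lh_l\,\frac{\partial q_a}{\partial z_l}\pmod I .
\]
Substitute $z_l-h_l$ for $z_l$, and add to each $f_a$ a suitable combination of the generators with coefficients of degree $j$. This removes the terms $g_a$. The process converges as $j\to\infty$, and gives $R\cong k[[z]]/(q_a)$.
\end{proof}

\section{Tilting objects from del Pezzo manifolds}

In this section we construct the tilting objects and deduce Theorems A and B. A label on an arrow denotes its multiplicity.

\begin{theorem}\label{thm:tilting}
Let $S$ be the cone over a del Pezzo manifold $V$ of degree at least $5$, and let $d=\dim S$. Then $\sing(S)$ has a tilting object whose endomorphism algebra is the path algebra of the following quiver.
\begin{center}\upshape\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|p{3.4cm}|p{6.6cm}}
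$d$ & $V$ & $Q$\\ \hline
$3$ & $\PP^2$ blown up at $r\leq3$ points & $u\xrightarrow{3-r}v$, and $u\leftarrow w_i\to v$ for $1\leq i\leq r$\\
$3$ & $\PP^2$ blown up at $4$ points & the star with five arms of length one\\
$3$ & $\PP^1\times\PP^1$ & $\bullet\xrightarrow{2}\bullet\xleftarrow{2}\bullet$\\
$4$ & $\PP^3$ & $\bullet\xrightarrow{6}\bullet$\\
$4$ & $\PP^3$ blown up at a point & $a\to b\xrightarrow{3}a'\to b'$ and $a\xrightarrow{3}b'$\\
$4$ & $(\PP^1)^3$ & the alternating hexagon with double arrows\\
$4$ & the flag threefold & the alternating square with multiplicities $1,3,1,3$\\
$5$ & $\PP^2\times\PP^2$ & $a_i\xrightarrow{3}b_j$ and $b_i\xrightarrow{3}a_j$ for $0\leq i<j\leq2$\\
$4,\dots,7$ & linear section of $\Gr(2,5)$ & $i\xrightarrow{m_{j-i}}j$ for $0\leq i<j\leq d-3$
\end{tabular}
\end{center}
In the last row, $(m_1,m_2,\dots)$ is $(3)$, $(2,2)$, $(1,4,1)$ or $(0,5,5,0)$ for $d=4,5,6,7$ respectively.
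\end{theorem}

Put $\TT=\sing(S)$, $\ell=d-2$ and $\sigma=(-1)[1]$. The Gorenstein parameter of $S$ is $\ell$, so the Serre functor of $\TT$ is $(-\ell)[d-1]=\sigma^\ell[1]$ \cite{KMV11}. We call a graded module \emph{linear} if the $i$th term of its minimal free resolution is generated in degree $i$. The t-structure in the next lemma is a special case of one constructed by G\'elinas \cite{Gel18}. We include a short proof.

\begin{lemma}\label{lem:heart}
The objects $\sigma^pN$, where $p\in\Z$ and $N$ is a linear Cohen--Macaulay module, form a hereditary heart $\HH$ in $\TT$.
\end{lemma}

\begin{proof}
We have $N\cong\sigma(\Omega N(1))$, so any two objects of $\HH$ can be written with the same $p$. If $N$ and $N'$ are linear and $i>0$, then $\Hom(N,\Omega^iN')=0$ for degree reasons. Thus $\Hom(\HH,\HH[-i])=0$.

Let $\bar S$ be the quotient of $S$ by a linear system of parameters. An indecomposable nonfree graded $\bar S$-module is killed by the socle $\bar S_2$, so it is generated in a single degree $j$. Its syzygy is indecomposable, and so is either generated in degree $j+1$ or isomorphic to $k(-j-2)$. Since $k$ is linear, a high syzygy of any graded $\bar S$-module is a direct sum of degree shifts of linear modules.

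Let $M$ be a high syzygy over $S$, with minimal resolution $P$, and let $j$ be the least degree of a generator of $M$. The generators of $P_i$ of degree $i+j$ span a subcomplex $P'$. Both $P'\otimes_S\bar S$ and $(P/P')\otimes_S\bar S$ are resolutions. By Nakayama's lemma, $P'$ and $P/P'$ are resolutions of Cohen--Macaulay modules. By induction, $M$ has a finite filtration whose factors, starting from the submodule, lie in $\HH[-j]$ with $j$ increasing. So $\HH$ is the heart of a bounded t-structure.

For $Y,Z\in\HH$ and $i\geq2$, we have $\Hom(Y,Z[i])\cong D\Hom(Z,\sigma^\ell Y[1-i])=0$.
\end{proof}

\begin{lemma}\label{lem:recog}
Let $(E_1,\dots,E_r)$ be a full exceptional collection in $\TT$ contained in one shift of $\HH$. Suppose that the Euler matrix $(\chi(E_a,E_b))$ equals $(1-N)^{-1}$, where $N$ has nonnegative entries. Then $T=\bigoplus E_a$ is tilting, and $\End(T)$ is the path algebra of the quiver with $N_{ab}$ arrows from $a$ to $b$.
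\end{lemma}

\begin{proof}
Let $(E,E')$ be an exceptional pair in $\HH$. A nonzero map $E\to E'$ is injective or surjective by \cite[Lemma 4.1]{HR82}, whose proof applies to any Hom-finite hereditary category. If such a map exists, then $\Ext^1(E,E')$ is a quotient of $\Ext^1(E',E')$ or of $\Ext^1(E,E)$, so it vanishes. Hence the graded Hom space of any exceptional pair in $\TT$ is concentrated in one degree.

The Euler matrix has nonnegative entries, so $T$ is tilting. The algebra $\Lambda=\End(T)$ has finite global dimension, and
\[
 \Ext^i_\Lambda(D\Lambda,\Lambda)=\Hom(\sigma^\ell T[1],T[i])=0\quad\text{for }i\geq3.
\]
So its global dimension is at most $2$. The simple $\Lambda$-modules form an exceptional collection whose Euler matrix is the transpose of $1-N$. By the first paragraph, a nonzero $\Ext^2$ between two of them would give a positive off-diagonal entry. Therefore $\Lambda$ is hereditary, with the stated quiver.
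\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tilting}]
By \cite[Theorem 2.5]{Orl09} and its proof, the functor $\Psi(\mathcal F)=\bigoplus_{i\geq0}\mathbf R\Gamma(\mathcal F(i))$ induces an equivalence
\[
 \bd(V)/\langle\OO(1-\ell),\dots,\OO\rangle\cong\TT .
\]

\emph{Surfaces.} Here $\ell=1$, and it suffices to give a full strong exceptional collection beginning with $\OO$. On $\PP^1\times\PP^1$, take $(\OO,\OO(1,0),\OO(0,1),\OO(1,1))$.

On a blow-up of $\PP^2$, let $H$ be the class of a line and let $B=\sum B_i$ be the sum of the exceptional curves. For $r\leq3$, take the collection \cite{Kin97}
\[
 (\OO,\ \OO(H-B_1),\dots,\OO(H-B_r),\ \OO(H),\ \OO(2H-B)).
\]
The Hom spaces from $\OO(H-B_i)$ to the last two terms have dimensions $1$ and $4-r$. The Hom space between the last two terms has dimension $3-r$. Composition with a nonzero map of line bundles is injective, so there are no relations.

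For $r=4$, take the three-block collection of \cite{KN98}. It consists of $\OO$, a bundle of rank $2$, and five pairwise orthogonal line bundles. The Hom space from the second term to each of the five is one-dimensional.

\emph{The product $(\PP^1)^3$.} The bundles $\OO(a,b,c)$ with $a,b,c\in\{-1,0\}$ form a full strong exceptional collection which begins with $\OO(-1)$ and ends with $\OO$. The six remaining bundles give the hexagon.

\emph{The other cases.} We use a full exceptional collection
\begin{equation}\label{eq:lef}
 (\mathcal A(1-\ell),\OO(1-\ell),\dots,\mathcal A(-1),\OO(-1),\mathcal A,\OO),
\end{equation}
where $\mathcal A$ consists of one or two bundles.
\begin{itemize}
\item On $\PP^3$, let $\mathcal A$ be the tautological line bundle.
\item On a linear section of $\Gr(2,5)$, let $\mathcal A$ be the tautological subbundle $\mathcal U$ of rank $2$ \cite[Section 6.1]{Kuz06}.
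\item The flag threefold and the blow-up of $\PP^3$ are $\PP^1$-bundles over $\PP^2$. Let $h$ be the pullback of a line, write $\OO(1)=\OO(H+h)$, and let $\mathcal A=(\OO(-H),\OO(-h))$. The projective bundle formula gives the collection with classes $-H-2h$, $-H-h$, $-H$, $-2h$, $-h$, $0$. Mutating $\OO(-2h)$ to the left end replaces it, up to shift, by $\OO(-2H-h)$. This gives \eqref{eq:lef}.
\item On $\PP^2\times\PP^2$, let $\mathcal A=(\OO(-1,0),\OO(0,-1))$. Semiorthogonality follows from the K\"unneth formula. The Koszul complex in the first factor shows that \eqref{eq:lef} generates all $\OO(a,-2)$ and $\OO(a,-1)$. The one in the second factor gives $\OO(-2,0)$, and fullness follows.
\end{itemize}

For $A\in\mathcal A$, put $M_A=\Psi(A)$. By semiorthogonality, $\mathbf R\Gamma(A(i))=0$ for $1-\ell\leq i\leq0$. Hence
\begin{equation}\label{eq:objects}
 \Psi(A(j))[-j]\cong\sigma^{-j}M_A\qquad(1-\ell\leq j\leq0).
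\end{equation}
In the quotient by an exceptional object $L$, the Hom complex from $E$ to $E'$ is the cone of
\begin{equation}\label{eq:cone}
 \mathbf R\!\Hom(L,E')\otimes\mathbf R\!\Hom(E,L)\to\mathbf R\!\Hom(E,E').
\end{equation}
Applying this repeatedly, we see that the objects \eqref{eq:objects} form a full exceptional collection in $\TT$. Up to the signs $(-1)^j$, their inverse Euler matrix is obtained from that of \eqref{eq:lef} by deleting the rows and columns of the $\OO(j)$.

We check that these objects lie in one shift of $\HH$. This is clear if $\mathcal A$ has one member. On the flag threefold and on $\PP^2\times\PP^2$, an automorphism of $S$ exchanges the two objects $M_A$. On the blow-up of $\PP^3$, write $M_1$ and $M_2$ for them. The exceptional divisor gives a nonzero map $M_1\to M_2$. By \eqref{eq:cone}, we also have $\Hom(\sigma M_2,M_1)=\bigwedge^2H^0(\OO(h))\neq0$. So $M_1$ and $M_2$ lie in the same shift.

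It remains to compute the matrix $N$ of Lemma \ref{lem:recog}. For $\ell=2$, formula \eqref{eq:cone} gives
\[
 \chi(\sigma M_A,M_{A'})=\chi(A^*)\,\chi(A'(1))-\chi(A^*\otimes A'(1)).
\]
On $\PP^3$ this is $16-10=6$. On its blow-up, the Euler matrix of $(\sigma M_1,\sigma M_2,M_1,M_2)$ is
\[
 \begin{pmatrix}1&1&3&6\\0&1&3&3\\0&0&1&1\\0&0&0&1\end{pmatrix},
\]
which counts the paths in the stated quiver.

In general, the Euler matrix of \eqref{eq:lef} is block triangular and constant along diagonals. It is encoded, modulo $t^\ell$, by the matrix
\[
 \mathcal E(t)=\Big(\sum_{j\geq0}\chi(A,A'(j))\,t^j\Big)_{A,A'\in(\mathcal A,\OO)} .
\]
Thus $1-N$ is encoded by the $\mathcal A$-block of $\mathcal E(-t)^{-1}$. The matrix $(1-t)^d\mathcal E(t)$ is unchanged on passing to a hyperplane section. On $\Gr(2,5)$, by the Borel--Weil--Bott theorem, and on $\PP^2\times\PP^2$, it is respectively
\[
 \begin{pmatrix}1+18t+t^2&5+5t\\5t+5t^2&1+3t+t^2\end{pmatrix},\qquad
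 \begin{pmatrix}p&6t&3+3t\\6t&p&3+3t\\3t+3t^2&3t+3t^2&p\end{pmatrix},
\]
where $p=1+4t+t^2$. The $\mathcal A$-blocks of $\mathcal E(-t)^{-1}$ are therefore
\[
 (1+t)^{d-4}(1-3t+t^2)\qquad\text{and}\qquad(1+t)^{d-4}\big(1-(1+3\epsilon)t+t^2\big),
\]
where $\epsilon=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The second formula includes the flag threefold, which is a hyperplane section of $\PP^2\times\PP^2$. Modulo $t^{d-2}$, the first is
\[
 1-3t,\qquad 1-2t-2t^2,\qquad 1-t-4t^2-t^3,\qquad 1-5t^2-5t^3
\]
for $d=4,5,6,7$. The second is $1-(1+3\epsilon)t$ for $d=4$, and $1-3\epsilon t-3\epsilon t^2$ for $d=5$. In each case $N$ is nonnegative, and Lemma \ref{lem:recog} gives the stated quiver.
\end{proof}

\begin{proof}[Proof of Theorem A]
Condition (2) gives a precovering, which is dense by Theorem \ref{thm:mult}. So (2) implies (1). By Theorems \ref{thm:mult} and \ref{thm:necessary}, (1) implies (3).

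Assume (3). For simple singularities, Dynkin quivers are obtained in \cite{Yam13}, \cite{BIY20} and \cite{KST07} in dimensions $0$, $1$ and $2$. The other dimensions follow from the graded form of Kn\"orrer periodicity \cite{Kno87}. In case b), the ring is graded, and the tilting object of \cite{Yam13} gives the Kronecker quiver with $n$ arrows. In case c), the tilting object of \cite{BIY20} gives the $m$-subspace quiver, as observed in \cite{Han23}. Case d) is Theorem \ref{thm:tilting}.

For the last assertion, take the precovering given by (2). After our reductions, $F$ is a degree shift and $X$ is a degree shift of $k$. By Lemma \ref{lem:indec} and \eqref{eq:two},
\[
 \widehat U^1=\Hom(X,F^{-1}X[1])\oplus\Hom(X,X[1]).
\]
So $\widehat U^1$ is concentrated in internal degree $0$ and one other degree. Its graded subspace $U^1=D(\m/\m^2)$ has no part of degree $0$. Hence $S$ is generated in a single degree.
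\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $\CC$ is the cluster category $\bd(kQ)/\tau^{-1}[1]$. Its Serre functor is $[2]$, so $[d-3]\cong\mathrm{id}$. If $R$ is not a hypersurface, then $d=3$ by (S5), and Theorem A applies.

If $R$ is a hypersurface, then it is simple and $[2]\cong\mathrm{id}$. The projective and the injective module at each vertex then become isomorphic in $\CC$. They are therefore isomorphic as modules \cite{BMRRT06}, and $Q$ has no arrows. Thus $\CC$ is semisimple, with an even number of indecomposable objects. By the Auslander--Reiten quivers of the simple singularities \cite{Yos90}, $R$ is an ordinary double point of odd dimension.

Conversely, such a double point gives the cluster category of type $A_1$. For the cone over a del Pezzo surface, the degree shift $(1)$ is $\tau^{-1}[1]$. So $\pi(kQ)$ is a cluster tilting object of $\CC$ with endomorphism algebra $kQ$ \cite{BMRRT06}. An algebraic $2$-Calabi--Yau category with such an object is the cluster category of $Q$ \cite{KR08}.
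\end{proof}

We record two consequences. The first concerns the quotient singularities studied in \cite{AIR15, IT13, Thi20}. It shows that the two examples of Iyama--Yoshino are the only ones of their kind.

\begin{corollary}
Let $d\geq3$, and let $\Gamma<SL(d,k)$ be a nontrivial finite group acting freely outside the origin. Give $S=k[x_1,\dots,x_d]^\Gamma$ any positive grading. Then $\sing(S)$ has a tilting object with hereditary endomorphism algebra if and only if $\Gamma$ is $\frac13(1,1,1)$ or $\frac12(1,1,1,1)$ and $S$ is generated in a single degree.
\end{corollary}

\begin{proof}
The singularity has finite class group and nontrivial local fundamental group $\Gamma$. Simple singularities of dimension at least $3$ have simply connected links. The cone over $V$ has class group $\operatorname{Pic}V/\langle\OO(1)\rangle$, and its link is simply connected if $\OO(1)$ is primitive. In Theorem \ref{thm:fujita}, this leaves only $\PP^2$ and $\PP^3$. Now apply Theorems A and \ref{thm:tilting}.
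\end{proof}

The second describes the vector bundles without intermediate cohomology, in all ranks, on the fifteen manifolds.

\begin{corollary}
Let $V$, $S$ and $Q$ be as in Theorem \ref{thm:tilting}, and let $R$ be the completion of $S$. There are bijections between the isomorphism classes of
\begin{enumerate}[a)]
\item indecomposable representations of $Q$;
\item indecomposable nonfree Cohen--Macaulay $R$-modules;
\item indecomposable vector bundles $\mathcal F$ on $V$, other than the $\OO(j)$ and up to twist, such that $H^i(\mathcal F(j))=0$ for all $j$ and $0<i<\dim V$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:dense}, the set in b) is the set of $(1)$-orbits of indecomposable objects of $\TT$. So is the set in c). Since $(1)=\sigma^{-1}[1]$, each such orbit meets $\HH$ exactly once. The same is true of each $[1]$-orbit, and the $[1]$-orbits correspond to the set in a).
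\end{proof}

We end with the example of largest dimension.

\begin{example}
Let $S$ be the cone over $\Gr(2,5)$. It is the $7$-dimensional ring defined by the five submaximal Pfaffians of a generic skew-symmetric $5\times5$ matrix. Let $M=\bigoplus_jH^0(\mathcal U^*(j))$, a Cohen--Macaulay module of rank $2$. By \eqref{eq:objects},
\[
 M\oplus\Omega M(1)\oplus\Omega^2M(2)\oplus\Omega^3M(3)\oplus\Omega^4M(4)
\]
is a tilting object in $\sing(S)$. Its endomorphism algebra is the path algebra of the pentagon
\[
 0\xrightarrow{5}2\xrightarrow{5}4\xleftarrow{5}1\xrightarrow{5}3\xleftarrow{5}0,
\]
in which the two vertices labelled $0$ are identified. By Theorem A, the completion of $S$ is the only Gorenstein ring of hereditary representation type of dimension at least $7$ which is not a hypersurface.
\end{example}

\end{document}
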